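\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CP}[1]{\mathbb{C}P^{#1}}
\newcommand{\PP}{\mathfrak{P}}
\newcommand{\ev}[2]{\langle #1,[#2]\rangle}
\newcommand{\spinc}{spin$^c$}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Sq}{Sq}

\title[Embedding $5$-manifolds in $\R^8$]{The Embedding Problem for non-simply-connected $5$-manifolds in $\R^8$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

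\begin{abstract}
We give a necessary and sufficient condition for a closed orientable smooth $5$-manifold, with arbitrary fundamental group, to embed smoothly in $\R^8$. The condition is an identity for Pontryagin squares on a \spinc{} null-bordism. As applications, we show that every spin $5$-manifold with $b_2>0$ embeds in $\R^8$, and that the lens space $L(d;q_0,q_1,q_2)$ does so if and only if $d$ is odd and $q_0^2+q_1^2+q_2^2$ is a square modulo $d$.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

A classical problem of geometric topology asks whether a given closed $n$-manifold embeds in $\R^m$; see \cite{Sk08} for a survey. In the metastable range $2m\geq 3(n+1)$, Haefliger \cite{Ha62} reduced it to a lifting problem. Thomas \cite{Th76} and Bausum \cite{Bau75} used this to study embeddings in $\R^{2n-2}$, which is possible for $n\geq 7$. Below that range there are few complete answers. The model result is the criterion of Bo\'echat and Haefliger \cite{BH70} for an orientable $4$-manifold to embed in $\R^7$, see also \cite{Fa94}.

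Every closed orientable $5$-manifold embeds in $\R^9$ \cite{HH63}, so the first question in dimension five concerns $\R^8$, and it lies outside the metastable range. The simply-connected case is covered by Barden's classification \cite{Ba65}. In general the existence of a \spinc{} structure is necessary. It is not sufficient: Levine \cite{Le63} and Mahowald \cite{Mah62}, refining a method of Massey \cite{Mas59}, proved that $\R P^5$ does not embed in $\R^8$. To our knowledge no criterion was known for general fundamental groups.

In this paper we solve the problem for all orientable $5$-manifolds. The surgery theory of embeddings \cite{Br68}, \cite[\S 11]{Wa99} requires a candidate for the homotopy type of the complement. We retain only a map from the complement to $\CP{\infty}$. This produces a $3$-connected model of $S^8$, and the problem becomes that of desuspending one stable homotopy class of the model. The use of bordism over $\CP{\infty}$ for complements in codimension three, together with the divisibility by $24$ that comes with it, appears in Crowley and Skopenkov's classification of embeddings of $4$-manifolds in $\R^7$ \cite{CS11}, which is based on Kreck's modified surgery \cite{Kr99}.

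We now fix the notation for the main result. Let $M$ be a closed connected oriented smooth $5$-manifold. A \spinc{} structure on an oriented manifold $X$ consists of a complex line bundle $L$ and a spin structure on $TX\oplus L$. Write $p=p_1/2$ for the degree four characteristic class of spin bundles, and put
\[c=c_1(L),\qquad \lambda=p(TX\oplus L),\qquad\text{so that}\quad 2\lambda=p_1(X)+c^2.\]
A \emph{minimal filling} of a \spinc{} structure on $M$ is a compact simply-connected \spinc{} $6$-manifold $W$ with \spinc{} boundary $M$ such that $c\colon H_2(W)\to\Z$ is an isomorphism. Every \spinc{} structure has one (Lemma \ref{lem:filling}). Put
\[H=H_2(W,M)\cong H^4(W),\]
and let $t\in H$ be the image of the generator of $H_2(W)$ on which $c$ is $1$. There is an exact sequence
\begin{equation}\label{eq:H}
H_2(M)\xrightarrow{\ c\ }\Z\xrightarrow{\ t\ }H\longrightarrow H_1(M)\longrightarrow 0,
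\end{equation}
and $H^2(W,M;A)=\Hom(H,A)$ for every abelian group $A$.

For $n\geq 2$ let $n'=2n$ if $n$ is even and $n'=n$ if $n$ is odd. Denote by $\PP\colon H^{2i}(-;\Z/n)\to H^{4i}(-;\Z/n')$ the Pontryagin square, which is the cup square for odd $n$. If $k\in\Z/n$, then $2k$ and $k^2$ are well defined in $\Z/n'$, and $k\mapsto 2k$ is injective.

\begin{theorem}\label{thm:main}
For a closed connected oriented smooth $5$-manifold $M$ the following statements are equivalent.
\begin{enumerate}[1.]
\item $M$ embeds smoothly in $\R^8$.
\item Some \spinc{} structure on $M$ has a minimal filling $W$ for which there exist $b\in H$ and $m\in\Z$ such that $2b=\lambda$ and
\begin{equation}\label{eq:main}
\ev{c\,\PP(x)}{W}=2\,x(t)\,x(b)+24\,m\,x(t)^2\quad\text{in }\Z/n'
\end{equation}
for all $n\geq 2$ and all $x\in H^2(W,M;\Z/n)$.
\item There is a \spinc{} structure on $M$ such that $b$ and $m$ as above exist for each of its minimal fillings.
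\end{enumerate}
\end{theorem}

Thus it is enough to test one filling for each \spinc{} structure. There are finitely many choices of $b$, and (\ref{eq:main}) amounts to a single equation in the finitely generated group $\Sym^2H$, see (\ref{eq:theta}). In many cases the filling can be eliminated from the statement. Let $\beta_n\colon H^1(M;\Z/n)\to H^2(M)$ be the Bockstein homomorphism, and consider the condition
\begin{equation}\label{eq:A}
w_2(M)\,y\,\beta_n(y)=0\ \text{ in }H^5(M;\Z/2)\quad\text{for all even $n$ and }y\in H^1(M;\Z/n).
\end{equation}

\begin{corollary}[See Subsection \ref{sec:betti}]\label{cor:betti}
If $M$ embeds in $\R^8$, then $M$ is \spinc{} and satisfies (\ref{eq:A}). Conversely, suppose that $M$ is \spinc.
\begin{enumerate}
\item If $w_2(M)$ is non-zero on $H_2(M;\Z)$ and (\ref{eq:A}) holds, then $M$ embeds in $\R^8$.
\item If $M$ is spin and $b_2(M)>0$, then $M$ embeds in $\R^8$.
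\item If $H_1(M)$ has no $2$-torsion and $b_2(M)>0$, then $M$ embeds in $\R^8$.
\item If $H_1(M)$ is torsion free and $b_2(M)=0$, then $M$ embeds in $\R^8$ if and only if $p_1(M)=0$.
\end{enumerate}
\end{corollary}

The theorem of Levine and Mahowald on $\R P^5$ is the case $d=2$ of the next result.

\begin{corollary}[See Subsection \ref{sec:lens}]\label{cor:lens}
The $5$-dimensional lens space $L(d;q_0,q_1,q_2)$, $d\geq 2$, embeds smoothly in $\R^8$ if and only if $d$ is odd and $q_0^2+q_1^2+q_2^2$ is congruent to a square (possibly $0$) modulo $d$.
\end{corollary}

In particular, smooth embeddability of $5$-manifolds in $\R^8$ is not a homotopy invariant and differs from piecewise linear embeddability (Remark \ref{rmk:PL}). We do not treat non-orientable manifolds.

Section \ref{sec:prelim} collects facts on Pontryagin squares, desuspension and projective bundles. In Section \ref{sec:model} we construct the model, prove the surgery theorem that turns a desuspension into an embedding, and compute the Pontryagin squares of the model. Theorem \ref{thm:main} is proved in Section \ref{sec:proof} and the two corollaries in Section \ref{sec:appl}.

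\section{Preliminaries}\label{sec:prelim}

Manifolds are smooth and compact, and coefficients are integral unless indicated. ``Framed'' means stably framed. We often omit pullbacks along bundle projections. The disc and sphere bundles of $\xi$ are denoted by $D(\xi)$ and $S(\xi)$.

\subsection{Pontryagin squares and desuspension}

\begin{lemma}\label{lem:P}
The Pontryagin square of (relative) classes modulo $n$ has the following properties.
\begin{enumerate}
\item $\PP(x+x')=\PP(x)+\PP(x')+2xx'$, and $\PP(x)$ reduces to $x^2$ modulo $n$. If $u$ is an integral class of even degree and $k\in\Z/n$, then $\PP(ku)=k^2u^2$.
\item For a pair $(X,X')$ and $y\in H^1(X';\Z/n)$, we have $\PP(\delta y)=\delta(n\cdot y\,\beta_ny)$ if $n$ is even, and $\PP(\delta y)=0$ if $n$ is odd.
\item If $x$ has degree $2$ and $a$ is an integral class of degree $2$, then $\PP(xa)=\PP(x)a^2$.
\end{enumerate}
\end{lemma}
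\begin{proof}
For odd $n$ everything is clear. For even $n$, (1) and (2) are due to Whitehead \cite{Wh49,Wh51}. The universal example for (3) is $K\wedge\CP{\infty}$ with $K=K(\Z/n,2)$, where
\[\PP(xa)=\alpha_1a+\alpha_2a^2+\alpha_3a^3,\qquad \alpha_i\in H^{8-2i}(K;\Z/n').\]
Since $\PP$ vanishes on double suspensions, $\alpha_1=0$. The map $\CP{\infty}\to K$ is onto on homology in degrees at most $4$, and $H_1(K)=H_3(K)=0$. So $\alpha_2$ and $\alpha_3$ can be computed with $x$ integral, where (1) applies.
\end{proof}

For an abelian group $G$ let $\Sym^2G=G\otimes G/(u\otimes v-v\otimes u)$. A homomorphism $x\colon G\to\Z/n$ induces $x^{(2)}\colon\Sym^2G\to\Z/n$ by $uv\mapsto x(u)x(v)$.

\begin{lemma}\label{lem:detect}
If $G$ is finitely generated and $h\in\Sym^2G$ satisfies $x^{(2)}(h)=0$ for all $n$ and $x$, then $h=0$.
\end{lemma}
\begin{proof}
Decompose $G$ into cyclic groups with generators $e_i$ and write $h=\sum_{i\leq j}h_{ij}e_ie_j$. The $i$-th coordinate functions show that $h_{ii}e_i^2=0$. Sums of the $i$-th and $j$-th coordinate functions then show that $h_{ij}e_ie_j=0$.
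\end{proof}

We identify the stable homotopy group $\pi_8^s(Z)$ with reduced framed bordism.

\begin{lemma}\label{lem:EHP}
Let $Z$ be a $3$-connected CW-complex. There is a natural homomorphism $h\colon\pi_8^s(Z)\to\Sym^2H_4(Z)$ whose kernel is the image of $\pi_8(Z)$. For a map $f\colon V\to Z$ from a closed framed $8$-manifold and $z\in H^4(Z;\Z/n)=\Hom(H_4(Z),\Z/n)$,
\[\ev{\PP(f^*z)}{V}=2\,z^{(2)}\big(h[V,f]\big).\]
\end{lemma}
\begin{proof}
Put $D_2Z=(Z\wedge Z)_{h\Z/2}$. The metastable EHP sequence \cite[Theorem 1.11]{Mi74} contains the natural exact sequence
\[\pi_8(Z)\to\pi_8^s(Z)\xrightarrow{\ h\ }\pi_8^s(D_2Z)\to\pi_7(Z).\]
The space $D_2Z$ is $7$-connected, so $\pi_8^s(D_2Z)=H_8(D_2Z)=\Sym^2H_4(Z)$.

For $Z=K(G,4)$ the map $h$ is an isomorphism. On $\pi_8^s(K(\Z,4))\cong\Z$, the number $\ev{f^*\iota^2}{V}$ is a homomorphism which takes even values by the Wu formula, and takes the value $2$ on $S^4\times S^4$. It is therefore $\pm2h$, and we fix the sign of $h$ to make it $2h$. The map $\pi_8^s(K(\Z,4))\to\pi_8^s(K(\Z/n,4))$ is onto, so the formula holds for $K(\Z/n,4)$. The general case follows by naturality.
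\end{proof}

\subsection{Fillings and projective bundles}

We use the vanishing of the bordism groups $\Omega_5^{\mathrm{Spin}^c}$ and $\Omega_5^{\mathrm{Spin}}(\CP{\infty})$, see \cite{St68}, and of $\Omega_5^{\mathrm{Spin}}(B\Z/2)\cong\Omega_5^{\mathrm{Spin}}\oplus\Omega_4^{\mathrm{Pin}^-}$, see \cite{KT90}.

\begin{lemma}\label{lem:filling}
Every \spinc{} structure on $M$ has a minimal filling. For any minimal filling, $\lambda\in 2H$.
\end{lemma}
\begin{proof}
Take a \spinc{} null-bordism $W$ and make $W\to B\mathrm{Spin}^c$ $3$-connected by surgery in the interior \cite[Corollary 1]{Kr99}. The result is a minimal filling. Modulo $2$ we have $\lambda=w_4(TW\oplus L)=w_4+w_2^2$. This is the fourth Wu class of $W$, which vanishes because $\dim W=6$.
\end{proof}

Let $E$ be a Hermitian bundle of rank $2$, with $L=\det E$, $c=c_1(E)$ and $b=c_2(E)$. Let $\xi=\mathfrak{su}(E)$, a real bundle of rank $3$. Then $S(\xi)$ is the projective bundle $P(E)$. Let $a\in H^2(P(E))$ be the first Chern class of the tautological line bundle, and orient the fibres so that $a$ has degree $1$ on them. The cohomology of $P(E)$ is free on $1,a$ over that of the base, and
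\begin{equation}\label{eq:a2}
a^2=ca-b.
\end{equation}
In particular, integration along the fibre sends $1,a,a^2$ to $0,1,c$.

We have $w_2(\xi)\equiv c$ and $p_1(\xi)=c^2-4b$. Over $BU(2)$ the virtual bundle $\xi-L$ has a unique spin structure, and its class $p$ is $-2b$. Hence, if the base $X$ is a manifold, spin structures on $TX\oplus\xi$ correspond to spin structures on $TX\oplus L$, and
\begin{equation}\label{eq:p}
p(TX\oplus\xi)=\lambda-2b.
\end{equation}

The non-trivial case of the next lemma concerns the manifold $SU(3)/S^1$, which plays a similar role in \cite{CS11}; see also \cite{KS91}.

\begin{lemma}\label{lem:DN}
Let $E$ be a rank $2$ bundle over $S^5$ and $N=P(E)$. Then $H^3(N;A)=H^4(N;A)=0$ for all $A$. Moreover $N$ bounds a spin manifold $D_N$ such that the projection extends to a map $D_N\to D^6$, the class $a$ extends over $D_N$, and $p(D_N)=a^2$.
\end{lemma}
\begin{proof}
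The first claim follows from the Leray--Hirsch theorem. Since $\pi_4(U(2))=\Z/2$, there are two bundles $E$. For the trivial one take $D_N=D^6\times S^2$, where $p=a^2=0$. The other has fibre $z^\perp$ over $z\in S^5\subset\mathbb{C}^3$, and we take
\[D_N=\{(z,\ell)\in D^6\times\CP{2}: z\perp\ell\}.\]
This is the disc bundle of $\ell^\perp$ over $\CP{2}$. Its stable tangent bundle is $3\ell^*-\ell$, which as a real bundle is $2\ell$. So it is spin with $p=a^2$.
\end{proof}

\section{A Homotopy Model for the Ambient Sphere}\label{sec:model}

Let $E$ be a rank $2$ Hermitian bundle over $M$, $\xi=\mathfrak{su}(E)$ and $Y=S(\xi)=P(E)$. Let $\mathrm{Cyl}\simeq\CP{\infty}$ be the mapping cylinder of $a\colon Y\to\CP{\infty}$, and write $a$ also for the generator of $H^2(\CP{\infty})$. Define
\[Z=D(\xi)\cup_Y\mathrm{Cyl}.\]

\begin{lemma}\label{lem:Z}
The space $Z$ is $3$-connected. For every abelian group $A$ there is an exact sequence
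\[0\to H^1(M;A)\to H^4(Z;A)\to A\xrightarrow{\ c\ }H^2(M;A).\]
The first map sends $y$ to the Mayer--Vietoris coboundary of $ya$. The second sends $z$ to the element $k$ with $z|_{\CP{\infty}}=ka^2$, and then $z|_M=-kb$.
\end{lemma}
\begin{proof}
By van Kampen's theorem $Z$ is simply-connected. The map
\[H^j(M;A)\oplus H^j(\CP{\infty};A)\to H^j(Y;A)=H^j(M;A)\oplus H^{j-2}(M;A)\,a\]
is bijective for $j=1,2$. For $j=3$ it is injective with cokernel $H^1(M;A)a$. By (\ref{eq:a2}), the class $ka^2$ on $Y$ is pulled back from $M$ exactly when $kc=0$, and it is then the pullback of $-kb$. Now apply the Mayer--Vietoris sequence.
\end{proof}

\subsection{From a desuspension to an embedding}

\begin{proposition}\label{prop:surgery}
Let $V$ be a closed framed $8$-manifold containing $D(\xi)$. Let $f\colon V\to Z$ be the identity on $D(\xi)$ and map the complement of $D(\xi)$ into $Z\setminus D(\xi)$. If $V$ is a framed boundary and $h[V,f]=0$, then $M$ embeds in $S^8$.
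\end{proposition}
\begin{proof}
By Lemma \ref{lem:EHP}, $(V,f)$ is framed bordant to a map $g\colon S^8\to Z$, where $S^8$ is framed as $\partial D^9$. Make the bordism transverse to $M\subset D(\xi)$, keeping it fixed on $V$. We obtain:
\begin{itemize}
\item a submanifold $M'\subset S^8$ and a $6$-manifold $B$ with $\partial B=M\sqcup M'$;
\item a map $F\colon B\to M$ which is the identity on $M$, such that $D(F^*\xi|_{M'})$ is a tubular neighbourhood of $M'$, mapped by $g$ to $D(\xi)$ as a bundle map, while the exterior $C'$ of $M'$ is mapped to $\mathrm{Cyl}$;
\item a framing of $D(F^*\xi)$ which agrees with that of $S^8$ on this neighbourhood.
\end{itemize}
The manifold $M'$ is non-empty, since it maps to $M$ with degree one.

By surgery in the interior of $B$ we make $F$ $3$-connected \cite[Theorem 1.2]{Wa99}. Since $F|_M$ is the identity, the pair $(B,M)$ is then $2$-connected. Wall \cite[Theorem 3]{Wa71} proved that an $n$-dimensional bordism which is $r$-connected relative to one end, $r\leq n-4$, has a handle decomposition on that end without handles of index at most $r$. We apply this with $n=6$, $r=2$ and turn the decomposition upside down. So $B$ is obtained from $M'\times I$ by attaching handles of index at most $3$.

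Glue $D(F^*\xi)$ to $D^9$ along the tubular neighbourhood of $M'$, and call the result $T$. It has the following two properties.
\begin{enumerate}[(a)]
\item $T$ is a connected spin $9$-manifold built from handles of index at most $3$.
\item $M$ is embedded in $\partial T$, and its exterior $C$ carries a class $a\in H^2(C)$ which has degree $1$ on the meridian $2$-sphere.
\end{enumerate}
Indeed, each handle of $B$ gives a handle of $T$ of the same index. Also $C=C'\cup S(F^*\xi)$, and the two pieces have maps to $\CP{\infty}$ which agree on their intersection.

We now make $T$ contractible by attaching handles along spheres in the interior of $C$. By (a), $\pi_i(\partial T)\cong\pi_i(T)$ for $i\leq 4$. By general position the pair $(\partial T,C)$ is $2$-connected, and spheres of dimension at most $3$ in $C$ may be taken embedded and disjoint.

First attach $2$-handles along circles in $C$ that generate $\pi_1(T)$, with framings chosen so that the spin structure extends. The class $a$ extends over the trace of these surgeries, so (a) and (b) persist. Now $T$ and $C$ are simply-connected.

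Next choose $2$-spheres in $C$ that generate $\pi_2(T)$. The meridian is null-homotopic in $T$, so after adding multiples of it we may assume that $a$ vanishes on these spheres. Their normal bundles are trivial because $T$ is spin. Attach $3$-handles along them. Again (a) and (b) persist. Now $T$ is $2$-connected, hence homotopy equivalent to a wedge of $3$-spheres.

Finally, $\pi_3(\partial T,C)\cong H_3(\partial T,C)\cong\Z$ is generated by a normal disc of $M$. Its boundary, the meridian, has infinite order in $\pi_2(C)$ by (b). So $\pi_3(C)\to\pi_3(\partial T)\cong H_3(T)$ is onto. Represent a basis of $H_3(T)$ by $3$-spheres in $C$. Their normal bundles are trivial since $\pi_2(SO(5))=0$. Attaching $4$-handles along them gives a contractible $9$-manifold whose boundary is simply-connected and contains $M$. By the $h$-cobordism theorem this manifold is $D^9$.
\end{proof}

\subsection{The Pontryagin squares of the model}\label{sec:V}

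Let $W$ be a minimal filling and $W^\circ$ the complement of an open ball in its interior. The inclusion $W^\circ\subset W$ induces isomorphisms on cohomology in degrees at most $4$, both absolute and relative to $M$. Let $E$ be a rank $2$ bundle over $W^\circ$ with $\det E=L$, and put $b=c_2(E)\in H$. Form $\xi$, $Y$ and $Z$ from $E|_M$.

The boundary of $P(E)$ is $Y\sqcup N$, where $N=P(E|_{S^5})$. With $D_N$ as in Lemma \ref{lem:DN}, put
\[P=P(E)\cup_ND_N,\qquad V=D(\xi)\cup_YP.\]
We orient $P$ and $V$ by the orientations of $W$ and of the fibres of $P(E)$. The projections fit together to a map $\pi\colon(V,D(\xi))\to(W,M)$. The class $a$ is defined on all of $P$. It gives a map $f\colon V\to Z$ which is the identity on $D(\xi)$ and sends the rest of $V$ into $Z\setminus D(\xi)$.

Let $\tau\in H^4(D_N,N)\cong H^4(D_N)$ correspond to $a^2$. We extend it by zero to any $8$-manifold containing $D_N$, and set $\varepsilon=\ev{\tau a^2}{D_N}$. If $E$ extends over $W$, then $P$ is the projective bundle of the extension and $\varepsilon=0$.

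\begin{lemma}\label{lem:formula}
There is an isomorphism $H_4(Z)\cong H$ with the following property. If $z\in H^4(Z;\Z/n)$ corresponds to $x\in H^2(W,M;\Z/n)$, then $z|_{\CP{\infty}}=x(t)a^2$ and
\[\ev{\PP(f^*z)}{V}=\ev{c\,\PP(x)}{W}-2\,x(t)\,x(b)+\varepsilon\,x(t)^2.\]
\end{lemma}
\begin{proof}
Let $A$ be any abelian group and let $z\in H^4(Z;A)$ restrict to $ka^2$ on $\CP{\infty}$. Consider the class
\[f^*z+k\,\pi^*b-k\tau\in H^4(V;A).\]
It vanishes on $D(\xi)$ by Lemma \ref{lem:Z}, it vanishes on $D_N$, and it equals $kca$ on $P(E)$ by (\ref{eq:a2}). Choose a lift $z'\in H^4(V,D(\xi);A)=H^4(P,Y;A)$. Since $H^3(N;A)=0$, the class $z'$ is determined by its restrictions to $(P(E),Y)$ and $D_N$. The Leray--Hirsch theorem therefore gives
\[z'=\pi^*(x)\,a+\pi^*\rho\quad\text{with}\quad x\in H^2(W,M;A),\ \rho\in H^4(W,M;A).\]
Another choice of $z'$ differs by the coboundary of a class in $H^3(M;A)$, and this changes only $\rho$. So $\psi(z)=x$ defines a homomorphism which is natural in $A$.

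Restricting to $P(E)$ shows that $x|_W=kc$ and $\rho|_W=0$. Thus $x(t)=k$, and in $H^4(V;A)$ we have
\begin{equation}\label{eq:fz}
f^*z=\pi^*(x)\,a-k\,\pi^*b+k\tau,
\end{equation}
where the first term is extended by zero from $(P,Y)$.

If $z$ is the coboundary of $ya$ with $y\in H^1(M;A)$, then $k=0$ and we may take $z'=\pm\delta(ya)=\pm\pi^*(\delta y)\,a$. Hence, up to sign, $\psi$ maps the exact sequence of Lemma \ref{lem:Z} to the exact sequence
\[0\to H^1(M;A)\to H^2(W,M;A)\to H^2(W;A)=A\xrightarrow{\ c\ }H^2(M;A)\]
and is the identity on the other three terms. So $\psi$ is a natural isomorphism $\Hom(H_4(Z),A)\cong\Hom(H,A)$, and it is induced by an isomorphism $H\cong H_4(Z)$.

Now take $A=\Z/n$ and apply Lemma \ref{lem:P} to (\ref{eq:fz}). Classes of positive degree pulled back from $W$ vanish on $D_N$, so their products with $\tau$ are zero. Also $b^2=0$. Therefore
\[\PP(f^*z)=\pi^*(\PP(x))\,a^2-2k\,\pi^*(xb)\,a+k^2\tau^2.\]
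The first two terms are evaluated by integration along the fibres of $P(E)$, and $\ev{\tau^2}{V}=\varepsilon$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

The implication $3\Rightarrow2$ follows from Lemma \ref{lem:filling}. The implications $2\Rightarrow1$ and $1\Rightarrow3$ are the two propositions below.

\begin{proposition}\label{prop:suff}
Let $W$ be a minimal filling and let $b\in H$ satisfy $2b=\lambda$. There is a unique element $\theta=\theta(W,b)\in\Sym^2H$ such that
\begin{equation}\label{eq:theta}
2\,x^{(2)}(\theta)=\ev{c\,\PP(x)}{W}-2\,x(t)\,x(b)
\end{equation}
for all $n$ and all $x\colon H\to\Z/n$. Condition (\ref{eq:main}) is equivalent to $\theta=12mt^2$, and if it holds then $M$ embeds in $\R^8$.
\end{proposition}
\begin{proof}
The manifold $W$ is simply-connected and $H^j(W;A)=H_{6-j}(W,M;A)=0$ for $j>4$. So it has the homotopy type of a $4$-complex. Hence there is a rank $2$ bundle $E$ over $W$ with $\det E=L$ and $c_2(E)=b$. By (\ref{eq:p}) the spin bundle $TW\oplus\mathfrak{su}(E)$ has $p=0$, so it is stably trivial. Thus the disc bundle of $\mathfrak{su}(E)$ over $W$ is a framed $9$-manifold. Its boundary is the manifold $V$ of Subsection \ref{sec:V}, with $\varepsilon=0$.

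Put $\theta=h[V,f]$. Lemmas \ref{lem:EHP} and \ref{lem:formula} give (\ref{eq:theta}). The uniqueness of $\theta$ and the reformulation of (\ref{eq:main}) follow from Lemma \ref{lem:detect}.

Suppose that $\theta=12mt^2$. The manifold $(S^2)^4$ is a framed boundary. Map it to $\CP{\infty}\subset Z$ by the sum of the four generators of $H^2$, so that $a^4$ has value $24$. By Lemmas \ref{lem:detect}, \ref{lem:EHP} and \ref{lem:formula}, its invariant $h$ is $12t^2$. Adding $|m|$ suitably oriented copies of it to $V$, we obtain a framed boundary with $h=0$. Proposition \ref{prop:surgery} now embeds $M$ in $S^8$, and hence in $\R^8$.
\end{proof}

\begin{proposition}\label{prop:nec}
An embedding $M\subset S^8$ determines a \spinc{} structure on $M$, after some choices, such that (\ref{eq:main}) can be solved on each of its minimal fillings.
\end{proposition}
\begin{proof}
Let $\xi$ be the normal bundle and $C$ the exterior, so that $S^8=D(\xi)\cup_YC$ with $Y=S(\xi)$. By Alexander duality, a generator $a$ of $H^2(C)\cong\Z$ has degree $\pm1$ on the fibres of $Y$. The Gysin sequence shows that the Euler class $W_3(\xi)$ vanishes, so $\xi=\mathfrak{su}(E)$ for a rank $2$ bundle $E$ over $M$. After changing the sign of $a$ and tensoring $E$ with a line bundle, we may assume that $a|_Y$ is the tautological class. Then $a\colon C\to\CP{\infty}$ defines a map $g\colon S^8\to Z$.

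A framing of $S^8$ gives a stable trivialization of $TM\oplus\xi$. It therefore gives a \spinc{} structure on $M$ with $L=\det E$. Let $W$ be any minimal filling of this structure. The obstructions to extending $E$ over $W^\circ$ with determinant $L$ lie in the groups $H^j(W^\circ,M;\pi_{j-1}(BSU(2)))$ with $j=5,6$. These vanish, since
\[H^j(W^\circ,M;A)\cong H_{6-j}(W^\circ,S^5;A)\cong\widetilde H_{6-j}(W;A)=0.\]
Choose an extension, put $b_0=c_2(E)\in H$, and form $P$, $V$ and $f$ as in Subsection \ref{sec:V}.

Consider the closed manifold $X=C\cup_YP$, oriented by $P$. The class $a$ is defined on $X$. The stable tangent bundle of $P(E)$ is pulled back from $TW^\circ\oplus\mathfrak{su}(E)$. The latter has a spin structure extending the one given by the trivialization over $M$, and this trivialization pulls back on $Y$ to the framing of $C$. As $N$ is simply-connected, $X$ is spin. Let
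\[\rho\in H^4(W^\circ,M)=H^4(W,M)\]
be the class $p$ of $TW^\circ\oplus\mathfrak{su}(E)$ relative to the trivialization, and put $j=\ev{c\rho}{W}$. Under $H^4(W,M)\cong H_2(W)\cong\Z$ the class $\rho$ corresponds to $j$. So (\ref{eq:p}) gives
\begin{equation}\label{eq:j}
\lambda-2b_0=jt.
\end{equation}

By Lemma \ref{lem:DN}, the classes $p(X)$ and $\pi^*\rho+\tau$ agree on $C\cup P(E)$ and on $D_N$. They are equal since $H^3(N)=0$. Hence $\ev{p(X)a^2}{X}=j+\varepsilon$. The integrality of the twisted $\hat A$-genus says that
\[\ev{(e^a-1)\hat A(X)}{X}=\tfrac1{24}\ev{a^4-p(X)a^2}{X}\]
is an integer $m$. Thus
\begin{equation}\label{eq:a4}
\ev{a^4}{X}=j+\varepsilon+24m.
\end{equation}

The manifolds $V=D(\xi)\cup P$ and $X=C\cup P$ have the piece $P$ in common, so
\[f_*[V]-a_*[X]=\pm g_*[S^8]\quad\text{in }H_8(Z).\]
For $z\in H^4(Z;\Z/n)$ we have $g^*z=0$. Consequently, if $z$ corresponds to $x$, then
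\[\ev{\PP(f^*z)}{V}=x(t)^2\ev{a^4}{X}.\]
Together with Lemma \ref{lem:formula} and (\ref{eq:a4}) this yields
\begin{equation}\label{eq:almost}
\ev{c\,\PP(x)}{W}=2\,x(t)\,x(b_0)+(j+24m)\,x(t)^2.
\end{equation}

It remains to absorb $j$. If $j$ is even, put $u=(j/2)t$. If $j$ is odd, then (\ref{eq:j}) and Lemma \ref{lem:filling} show that $t=2v$ for some $v\in H$, and we put $u=jv$. In both cases $2u=jt$ and $2x(t)x(u)=jx(t)^2$ in $\Z/n'$. Indeed, in the second case both sides are $4js^2$, where $s$ is an integer representing $x(v)$. So $b=b_0+u$ satisfies $2b=\lambda$, and (\ref{eq:almost}) becomes (\ref{eq:main}).
\end{proof}

\section{Some Applications}\label{sec:appl}

We first extract two parts of the obstruction $\theta$. For a \spinc{} manifold put
\[\mu=\lambda-c^2,\qquad\text{so that}\quad 2\mu=p_1-c^2.\]
Recall that the map $H\to H_1(M)$ in (\ref{eq:H}) is Poincar\'e dual to the restriction $H^4(W)\to H^4(M)$.

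\begin{lemma}\label{lem:parts}
Let $W$ be a minimal filling and $2b=\lambda$.
\begin{enumerate}
\item The image of $\theta$ in $\Sym^2H_1(M)$ vanishes if and only if (\ref{eq:A}) holds.
\item $2\theta=-t\mu$.
\item Suppose that $H$ has no $2$-torsion and that multiplication by $t$ is injective from $H$ to $\Sym^2H$. Then $\theta\in12\Z t^2$ if and only if $\mu\in24\Z t$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The homomorphisms $x$ that factor through $H_1(M)$ are the classes $\delta y$ with $y\in H^1(M;\Z/n)$. They satisfy $x(t)=0$. By Lemma \ref{lem:P}(2), the right side of (\ref{eq:theta}) is then $0$ for odd $n$ and $n\ev{c\,y\,\beta_ny}{M}\in\Z/2n$ for even $n$. Since $c|_M$ reduces to $w_2(M)$, the claim follows from Lemma \ref{lem:detect}.

(2) Reduce (\ref{eq:theta}) modulo $n$. As $x|_W=x(t)c$, we get
\[x^{(2)}(2\theta)=x(t)x(c^2)-x(t)x(\lambda)=x^{(2)}(-t\mu).\]
Apply Lemma \ref{lem:detect}.

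(3) The group $\Sym^2H$ has no $2$-torsion. So by (2) the equation $\theta=12mt^2$ is equivalent to $t(\mu+24mt)=0$.
\end{proof}

\begin{lemma}\label{lem:24}
Let $M$ be spin and let $\ell$ be a complex line bundle over $M$. Give $M$ the resulting \spinc{} structure with $L=\ell^{24}$. If $\mu=0$ on $M$, then $\mu\in24\Z t$ on every minimal filling $W$.
\end{lemma}
\begin{proof}
Choose a spin null-bordism $W'$ of $M$ over which $\ell$ extends, and let $X=W\cup-W'$. This is a closed \spinc{} manifold. The index of its Dirac operator is $-\ev{c\mu}{X}/24$, so $\ev{c\mu}{X}\in24\Z$.

By assumption $\mu$ lifts to a class $(\rho,\rho')\in H^4(X,M)=H^4(W,M)\oplus H^4(W',M)$. On $W'$ the class $c$ is divisible by $24$. Hence $\ev{c\rho}{W}\in24\Z$. Finally, on $W$ we have $\mu=\ev{c\rho}{W}\,t$.
\end{proof}

\subsection{Conditions on the homology}\label{sec:betti}

\begin{lemma}\label{lem:div4}
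If $M$ is spin and $e\in H^2(M)$, then $p(M)+2e^2\in4H^4(M)$.
\end{lemma}
\begin{proof}
For $y\in H^1(M;\Z/2)$ we have $e^2y=\Sq^2(ey)=w_2\,ey=0$. So $e^2\in2H^4(M)$ by Poincar\'e duality.

Now let $y\in H^1(M;\Z/4)$. Choose a spin null-bordism $W'$ over which $y$ modulo $2$ extends. Then $\delta y\in H^2(W',M;\Z/4)$ is zero modulo $2$, so $\delta y=2x$ with $x\in H^2(W',M;\Z/2)$. Therefore
\[\ev{y\,p(M)}{M}=\pm\ev{\delta y\cdot p(W')}{W'}=2\ev{x\,w_4(W')}{W'}=0,\]
because $w_4$ is the fourth Wu class of the spin $6$-manifold $W'$. Thus $p(M)\in4H^4(M)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:betti}]
The first statement follows from Theorem \ref{thm:main} and Lemma \ref{lem:parts}(1), since $t$ maps to zero in $H_1(M)$.

(1) The homomorphism $c\colon H_2(M)\to\Z$ is non-zero modulo $2$. We can change $c$ by twice any class, so we may choose the \spinc{} structure to make this homomorphism surjective. Then $t=0$ and $H=H_1(M)$, so $\theta=0$ by Lemma \ref{lem:parts}(1).

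(2) Choose a line bundle $\ell$ whose Chern class $e$ maps $H_2(M)$ onto $\Z$, and use the \spinc{} structure with $L=\ell^2$. Then $t$ has order $2$. The class $w_2(W)$ vanishes on $M$, so it lifts to $x_0\in H^2(W,M;\Z/2)$, and $x_0(t)=1$. Hence
\[H=G\oplus\Z/2\langle t\rangle,\qquad G=\ker x_0\cong H_1(M).\]
Since $\lambda\in2H$, it lies in $G$. On $M$ we have $\lambda=p(M)+2e^2$, so Lemma \ref{lem:div4} gives $\lambda=4u$ with $u\in G$. Take $b=2u$ and consider the components of
\[\theta\in\Sym^2G\oplus(G/2G)\,t\oplus\Z/2\langle t^2\rangle.\]

The first component is zero by Lemma \ref{lem:parts}(1). The second is detected by the differences
\[(x_0+\delta y)^{(2)}(\theta)-x_0^{(2)}(\theta)-(\delta y)^{(2)}(\theta),\qquad y\in H^1(M;\Z/2).\]
By (\ref{eq:theta}) such a difference equals $\ev{c\,x_0\,\delta y}{W}-(\delta y)(b)$. This is zero, since $\delta y$ vanishes in $H^2(W;\Z/2)$ and $b\in2H$. So $\theta$ is $0$ or $t^2$. Replacing $b$ by $b+t$ changes $\theta$ by $t^2$, and one of the two choices gives $\theta=0$.

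(3) The classes $\beta_ny$ have odd order, so (\ref{eq:A}) holds. If $w_2$ is non-zero on $H_2(M)$, apply (1). Otherwise $w_2\in\mathrm{Ext}(H_1(M),\Z/2)=0$, and (2) applies.

(4) Here $H^2(M)=0$. So $M$ is spin and its only \spinc{} structure has $L$ trivial. By (\ref{eq:H}), $H$ is free and $t\neq0$, so Lemma \ref{lem:parts}(3) applies. If $\mu\in24\Z t$, then $\mu=0$ on $M$, and the converse holds by Lemma \ref{lem:24}. Since $H^4(M)\cong H_1(M)$ is torsion free, $\mu=0$ on $M$ if and only if $p_1(M)=0$.
\end{proof}

\begin{remark}
The obstruction in Corollary \ref{cor:betti}(4) does occur. By \cite{Wa64}, the manifold $K3\,\#\,(S^2\times S^2)$ has a diffeomorphism acting as $-1$ on $H_2$. Its mapping torus $M$ is spin, with $H_1(M)=\Z$, $b_2(M)=0$ and $p_1(M)\neq0$. So $M$ does not embed in $\R^8$, although $M\,\#\,(S^2\times S^3)$ does.
\end{remark}

\subsection{Lens spaces}\label{sec:lens}

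Let $M=L(d;q_0,q_1,q_2)$, where the $q_i$ are prime to $d$. Let $\ell$ be the line bundle given by the standard character of $\Z/d$, and put $u=c_1(\ell)$. Then $u$ and $u^2$ generate $H^2(M)\cong\Z/d$ and $H^4(M)\cong\Z/d$, and $H_2(M)=0$. The stable tangent bundle is $\bigoplus_i\ell^{q_i}$. Hence
\[w_2(M)=(q_0+q_1+q_2)u,\qquad p_1(M)=Q\,u^2,\quad\text{where }Q=q_0^2+q_1^2+q_2^2.\]

\begin{proof}[Proof of Corollary \ref{cor:lens}]
Suppose that $d$ is even. Then the $q_i$ are odd, so $w_2=u$ modulo $2$. Take $y\in H^1(M;\Z/d)$ with $\beta_dy=u$. The class $yu^2$ generates $H^5(M;\Z/d)$, so (\ref{eq:A}) fails and $M$ does not embed.

Suppose that $d$ is odd. Then $M$ is spin, and its \spinc{} structures are classified by $c=su$ with $s\in\Z/d$. On $M$ we have $2\mu=(Q-s^2)u^2$.

We check the hypotheses of Lemma \ref{lem:parts}(3). By (\ref{eq:H}), $H$ is an extension of $\Z/d$ by $\Z t$. So it has no $2$-torsion, and it has generators $t,v$ with a single relation $r=dv-s't$, for some $s'\in\Z$. The groups $H$ and $\Sym^2H$ are the parts of degrees $1$ and $2$ of the ring $\Z[t,v]/(r)$. As $t$ is a prime of $\Z[t,v]$ which does not divide $r$, it is not a zero divisor in this ring. Hence $M$ embeds if and only if $\mu\in24\Z t$ for some \spinc{} structure and minimal filling.

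If $\mu\in24\Z t$, then $\mu=0$ on $M$, so $Q\equiv s^2\pmod d$. Conversely, let $Q\equiv s^2\pmod d$. If $3$ divides $d$, then $Q\equiv0\pmod3$, so $3$ divides $s$. In every case $su$ is divisible by $24$ in $H^2(M)$. For the structure with $c=su$ we have $\mu=0$ on $M$, and Lemma \ref{lem:24} gives $\mu\in24\Z t$.
\end{proof}

\begin{remark}\label{rmk:PL}
The lens spaces $L(5;1,1,1)$ and $L(5;1,1,2)$ are homotopy equivalent, since $2$ is a cube modulo $5$ \cite{Ol53}. By Corollary \ref{cor:lens} the second embeds smoothly in $\R^8$ and the first does not. On the other hand, a homotopy equivalence from a closed PL manifold to a compact PL manifold of dimension at least three higher is homotopic to a PL embedding \cite[\S11]{Wa99}. Applying this to a tubular neighbourhood of $L(5;1,1,2)$ shows that $L(5;1,1,1)$ embeds piecewise linearly in $\R^8$.
\end{remark}

\end{document}
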